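\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,url}
\usepackage[centering,text={14.5cm,23cm}]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\CC{\mathbb{C}}
\newcommand\DD{\mathbb{D}}
\newcommand\PP{\mathbb{P}}
\newcommand\RR{\mathbb{R}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\cR{\mathcal{R}}
\newcommand\bE{\mathbf{E}}
\newcommand\bi{{\bar\imath}}
\newcommand\bj{{\bar\jmath}}
\newcommand\Res{\operatorname{Res}}
\newcommand\PGL{\operatorname{PGL}}
\renewcommand\setminus{\smallsetminus}

\begin{document}

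\title{Density of rational curves on quintic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that rational curves are dense, in the Euclidean topology, on every
quintic threefold outside a proper real algebraic subset of the space of
quintics. In fact every holomorphic disc in such a threefold is a uniform limit
of rational curves. The curves come from the degeneration to the normal cone of
a six-nodal plane section, by a gluing construction with estimates independent
of the degree.
\end{abstract}

\maketitle
\tableofcontents

%=====================================================================
\section{Introduction}

\subsection{Statement of results}
A basic purpose of degeneration methods in Gromov--Witten theory is to obtain
curves on a smooth variety from simpler curves on a singular one. The
decomposition formula of Abramovich, Chen, Gross and Siebert \cite{ACGS} sorts
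the limiting curves by tropical type. Their theory of transverse maps, which
extends \cite{NS}, constructs such limits. These tools treat one curve class at
a time. They locate the resulting curves only on fibres near the singular one,
and how near depends on the class. So they leave open how the curves of all
degrees are distributed on one fixed variety.

We answer this question for almost every quintic threefold $X\subset\PP^4$.
Clemens' conjecture predicts that a very general quintic contains only finitely
many rational curves of each degree. Nevertheless, the rational curves satisfy
Runge's theorem.

\begin{theorem}[Approximation by rational curves]
\label{Thm:main}
There is a proper real algebraic subset of $H^0(\PP^4,\cO(5))$ such that every
quintic $X$ with equation outside this subset is smooth and has the following
property. For each compact set $K\subset\PP^1$, every holomorphic map from a
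neighbourhood of $K$ to $X$ is a uniform limit on $K$ of morphisms $\PP^1\to X$.
\end{theorem}

Taking for $K$ a disjoint union of discs gives:

\begin{corollary}[Density]
\label{Cor:density}
For $X$ as in Theorem~\ref{Thm:main}, the union of the rational curves is dense
in $X$ in the Euclidean topology. Any finite collection of non-empty open
subsets of $X$ is met by one irreducible rational curve. For every $k$, the
$k$-jets of rational curves are dense among the $k$-jets of holomorphic curves.
\end{corollary}

Since the Kobayashi pseudodistance is continuous, it vanishes identically on
$X$. Applying the theorem repeatedly to the union of a disc and a point also
produces an entire curve with dense image. The rational curves we construct are
components of infinitesimally rigid stable maps, each contributing $1$ to a
Gromov--Witten invariant (Remark~\ref{Rem:rigid}).

\begin{remark}
The quintics covered by Theorem~\ref{Thm:main} form a dense open set of full
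measure. The excluded set is real algebraic, and not necessarily complex
algebraic, because the proof needs certain invariants of a plane section to be
non-real (Definition~\ref{Def:admissible}). We do not know whether the
conclusion holds for the remaining smooth quintics. We prove nothing about the
finiteness predicted by Clemens.
\end{remark}

Here is the geometry behind the proof. A general quintic has a plane section
$\Gamma$ with six nodes. Degenerate $X$ to the normal cone of $\Gamma$. The cone
is the total space of $\cO_\Gamma(1)^{\oplus2}$, and it has normal crossings
along the six planes over the nodes. Each of these planes contains a line of
double points of the total family. As in the example of \cite[\S5.2]{ACGS}, a
limiting curve which meets one of the planes either continues on the other
branch or stops at a double point. Trees of sections over copies of the
normalization of $\Gamma$ are curves of this kind. If such a tree has one loose
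end, that end moves in a line, which we call the \emph{slope} of the tree. The
main point is that these slopes are dense in $\PP^1$. Using long trees, one can
then close up a curve with many holes while moving it very little.

Rigid rational curves of unbounded degree on a very general quintic were
constructed by Clemens and Katz \cite{Cl,Ka}, and the rational curves are known
to be Zariski dense. See Voisin \cite{Vo}, who proposes to study the Kobayashi
pseudometric through chains of rational curves in small neighbourhoods of $X$ in
projective space. The closest result in the Euclidean topology is that of Chen
and Lewis \cite{CL}. They prove density of rational curves on polarized K3
surfaces outside a meagre subset of moduli, using elliptic fibrations.
Approximation by transcendental curves is the subject of the Oka-1 property of
\cite{AF}. The stronger Oka property has recently been obtained for K3 surfaces
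\cite{OAI} and for some fibred Calabi--Yau manifolds \cite{XZ,ADGWX}. A quintic
has no fibration, and Oka properties do not produce rational curves, as complex
tori show.

The paper is organized as follows. In \S\ref{Sec:prelim} we describe slopes by
an interpolation problem, choose $\Gamma$, and set up moduli of bordered curves.
The density of slopes is proved in \S\ref{Sec:slopes}. In \S\ref{Sec:caps} we
smooth chains of trees of arbitrary length and pass to the limit. The resulting
curves are used in \S\ref{Sec:filling} to fill holes lying near a point of
$\Gamma$. In \S\ref{Sec:proof} a Hartogs argument moves all holes to this
region, and the theorem follows.

\subsection{Acknowledgements}
Several ideas are borrowed. Trees covering a nodal rational curve appear in the
work of Bryan, Katz and Leung \cite{BKL}. Lemma~\ref{Lem:selection} uses the
covering mechanism of the blenders of Bonatti and D\'iaz \cite{BD}. Replacing
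$\bar\partial f$ by many small bubbles, as in \S\ref{Sec:filling}, is
Donaldson's approach to Runge theorems \cite{Do}, see also \cite{Go}. Removing
obstructions by attaching teeth is familiar from \cite{GHS}.

\subsection{Conventions}
We work over $\CC$, in the Euclidean topology unless stated otherwise. A
\emph{slope} is a line in $\CC^2$, viewed also as a point of $\PP^1$ with
coordinate $x/y$. The closed unit disc is $\Delta$. A \emph{planar curve} is a
holomorphic map from a compact connected Riemann surface of genus zero with
non-empty boundary. By Koebe's theorem its domain may be taken to be the
complement in $\PP^1$ of finitely many round discs. After shrinking the domain
slightly we may assume that the map extends across the boundary. Such maps have
dominating sprays, so they can be put in general position, keeping the image of
one point fixed. For this and other facts on Stein spaces we refer to
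\cite{Fo1}.

%=====================================================================
\section{Preliminaries}
\label{Sec:prelim}

\subsection{Six-nodal plane sections}
Let $X$ be a smooth quintic meeting the plane $x=y=0$ in an irreducible curve
$\Gamma$ with six nodes. The normal bundle of $\Gamma$ in $X$ is
$\cO_\Gamma(1)\otimes\CC^2$. Trivialize $\cO(1)$ by a general linear form. Near a
node $p$, the Morse lemma with parameters gives coordinates $(u,v,x,y)$ on
$\PP^4$ in which $X$ has the equation
\begin{equation}
\label{Eq:node}
uv=s(x,y)+O(|x|^2+|y|^2).
\end{equation}
Here $s$ is a linear form, non-zero because $X$ is smooth. Its kernel is a slope
$\sigma_p$.

Let $\nu:\PP^1\to\Gamma$ be the normalization and $t_1,\dots,t_{12}\in\CC$ the
points over the nodes. We call the indices $1,\dots,12$ \emph{branches}. Write
$\bi$ for the other branch through the same node as $i$, and $\sigma_i$ for the
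slope of that node. By a \emph{section} we mean a section of
$\nu^*\cO(1)\otimes\CC^2$, that is, a pair $a=(x(t),y(t))$ of polynomials of
degree at most $5$. The holomorphic volume form $\Omega$ of $X$ induces a
generator of $\omega_\Gamma(-2)$, which up to a constant is
\[
\Theta=\frac{dt}{\prod_k(t-t_k)}.
\]
For polynomials $Q$ of degree at most $10$ we have
\begin{equation}
\label{Eq:residue}
\sum_k\Res_{t_k}Q\,\Theta=0,
\end{equation}
and this is the only linear relation satisfied by these twelve residues.

\subsection{Slopes of trees}
Fix a branch $i$ and slopes $\tau=(\tau_j)_{j\ne i}$. We call $\tau$
\emph{regular} if the sections with $a(t_j)\in\tau_j$ for all $j\neq i$ form a
line, spanned by a section with $a(t_i)\ne0$. In this case put
\[
F_i(\tau)=[a(t_i)]\in\PP^1.
\]
Regularity is a Zariski open condition, and $F_i$ is holomorphic and
$\PGL_2$-equivariant. The values of any map $\PP^1\to\PP^1$ of degree $5$ at
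eleven of the points $t_j$ are regular. Indeed, if $a$ represents the map and
$\tilde a$ is another solution, then $\det(a,\tilde a)$ has eleven zeros and so
vanishes.

\begin{definition}
Let $\Lambda^\circ_1,\dots,\Lambda^\circ_{12}$ be the smallest subsets of $\PP^1$
such that $\sigma_j\in\Lambda_j^\circ$, and such that
$F_i(\tau)\in\Lambda^\circ_\bi$ whenever $\tau\in\prod_{j\neq i}\Lambda_j^\circ$
is regular. Let $\Lambda_j$ be the closure of $\Lambda_j^\circ$.
\end{definition}

The elements of $\Lambda_j^\circ$ are slopes of trees that can be attached to the
branch $j$.

Now fix $\tau_k$ for the ten branches $k\neq i,j$, the \emph{side slopes}.
Suppose that the space of sections satisfying these ten conditions is mapped
isomorphically to $\CC^2$ both by evaluation at $t_i$ and by evaluation at
$t_j$. Then $\tau_j\mapsto F_i(\tau)$ is a M\"obius transformation. We call it a
\emph{link} from $j$ to $\bi$.

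For a set $J$ of five branches put $y_J=\prod_{k\in J}(t-t_k)$.

\begin{definition}
\label{Def:admissible}
The plane section $\Gamma$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] For $i,j$ over different nodes, the side slopes $\sigma_k$ define a
link $g_{ij}$ from $j$ to $\bi$.
\item[(A2)] Some $\Lambda_j^\circ$ has at least three elements.
\item[(A3)] For some $i,j$ over different nodes, the multiplier $\mu$ of
$g_{\bj\bi}\circ g_{ij}$ satisfies $\mu+\mu^{-1}\notin\RR$.
\item[(A4)] There is no $J$ for which the residues of $y_J^2\Theta$ are all real
multiples of one complex number.
\end{enumerate}
\end{definition}

\begin{proposition}
\label{Prop:generic}
Every quintic outside a proper real algebraic subset is smooth and has an
admissible plane section.
\end{proposition}

\begin{proof}
The pairs $(X,\Gamma)$ form an irreducible variety of the same dimension as the
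space of quintics. It dominates that space, since a general quintic has
$17{,}601{,}000$ irreducible six-nodal plane sections \cite{Va},
\cite[Thm.~4.3]{KP}. The nodes of $\Gamma$ impose independent conditions on
quartics, so for fixed $\Gamma$ the six slopes $\sigma_p$ can be prescribed
freely. Pass to the finite cover on which the branches are numbered. It suffices
to show that on some component of this cover each condition holds outside a
semialgebraic set of positive codimension.

\textsc{Condition (A1).} This is Zariski open. Give slope $0$ to the node of $i$
and two others, and slope $\infty$ to the node of $j$ and the remaining two. Let
$x_i$ be the product of the $t-t_k$ over the five branches $k\ne i$ of slope
$0$. Let $y_j$ be the product over the five branches $k\neq j$ of slope
$\infty$. The solutions of the ten conditions are $(\alpha x_i,\beta y_j)$. So we
have a link, namely multiplication by $\phi_{ij}(t_i)/\phi_{ij}(t_j)$, where
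$\phi_{ij}=x_i/y_j$.

\textsc{Condition (A2).} Give slope $\infty$ to three nodes and distinct finite
slopes to the others. Then every $F_\bj((\sigma_k)_k)$ is defined, and exactly
one of $\sigma_j$ and $F_\bj((\sigma_k)_k)$ is infinite. So $\Lambda_j^\circ$
contains $\infty$ and a finite slope $\alpha_j$.

Fix $i$. For $J\not\ni i$, prescribe the slope $\infty$ on $J$ and $\alpha_j$ at
the other six branches $j\neq i$. This is regular, with a solution $(x,y_J)$, so
it gives a finite element of $\Lambda^\circ_\bi$. Suppose this element is
$\alpha_\bi$ for every $J$. By \eqref{Eq:residue} for $xy_J$, the functional
\[
Q\longmapsto\alpha_\bi\Res_{t_i}Q\Theta+\sum_{j\ne i}\alpha_j\Res_{t_j}Q\Theta
\]
kills every $y_J^2$. Its value on $\prod_{m=1}^5(t-s_m)^2$ is quadratic in each
$s_m$, and vanishes when the $s_m$ are distinct points among the eleven $t_j$,
$j\ne i$. Hence it vanishes for all $s_m$, and the functional is zero. Then its
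coefficients are all equal, which is false. So $\Lambda^\circ_\bi$ has three
elements, given by trees of bounded size. They remain defined and distinct on a
Zariski open set.

\textsc{Condition (A3).} For the slopes used for (A1) we have
\[
\mu=\frac{\phi_{ij}(t_i)\,\phi_{\bi\bj}(t_\bj)}
{\phi_{ij}(t_j)\,\phi_{\bi\bj}(t_\bi)}.
\]
There is a rational quintic with an ordinary triple point and three nodes,
namely the Cremona transform of a general nodal cubic through one of the three
base points. Let $\Gamma$ tend to it. Three nodes come together, and their six
branches collide in pairs. Let $i$ be a branch of one of these three nodes, and
$j$ a branch of a node which survives. Assign the slopes so that $t_i$ collides
with a branch of slope $0$ and $t_\bi$ with a branch of slope $\infty$. Then
$\mu\to0$. So $\mu+\mu^{-1}$ is a non-constant rational function on some
component.

\textsc{Condition (A4).} Given $J$, choose $i,j\notin J$ over different nodes.
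The parametrizations of plane quintics identifying the two roots of a quadratic
$q$ have the form $(qc_1:qc_2:c_3)$ up to $\PGL_3$, with $c_1,c_2$ cubics and
$c_3$ a quintic. This family is irreducible. It contains a curve with a cusp at
the double root of $q$ and five nodes, namely a Cremona transform of a quartic
with a cusp and two nodes. So on every component we can let $t_j$ tend to
$t_\bj$ with no other collision. Then $\Res_{t_j}y_J^2\Theta$ tends to $0$ or
$\infty$, while $\Res_{t_i}y_J^2\Theta$ has a finite non-zero limit. Their ratio
is therefore non-constant.
\end{proof}

From now on $X$ and an admissible $\Gamma$ are fixed.

\subsection{Bordered curves and their moduli}
Let $z:X\dashrightarrow\PP^1$ be a general pencil of hyperplane sections, and
$X^\circ$ the open set where $z$ is defined and submersive. Its complement has
dimension one. We may assume that $\Gamma\subset X^\circ$, and that $z\circ\nu$
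is finite-valued and \'etale at each $t_k$.

For a disc $\DD$ in the $z$-plane, let $W$ be the Banach algebra of absolutely
convergent Fourier series on $\partial\DD$. Write $W=W_+\oplus W_-$, where
elements of $W_+$ extend to $\DD$, and elements of $W_-$ extend to the exterior
and vanish at infinity. For $a\in W_+$ we write $a(0)$ for the value at the
centre. In coordinates $(z,x,y)$ on $X$, we identify $a\in W^2$ with its graph
over $\partial\DD$ and call it a \emph{loop}.

\begin{lemma}
\label{Lem:moduli}
Let $\Sigma$ be a compact bordered nodal curve without closed components. Let $f$
be an unramified holomorphic map from a neighbourhood of $\Sigma$ to $X^\circ$,
with normal bundle $N$. Assume that $z\circ f$ is finite, and \'etale on the
branches at the nodes, and that each boundary component is a loop. Then the
nearby bordered curves, with boundary over the same circles, form a complex
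Banach manifold $\cM(\Sigma)$. Their boundary loops depend holomorphically on the
point of $\cM(\Sigma)$. The tangent space at any point is the space $H^0(N)$ of
normal sections with boundary values in $W^2$.
\end{lemma}

\begin{proof}
Near the finitely many points where $z\circ f$ is not \'etale, $\Sigma$ is given
by $p^e=z$ or by $p^2=z^2$. Replace these equations by
\[
p^e+\beta_2p^{e-2}+\dots+\beta_e=z,\qquad p^2=z^2+\beta_1z+\beta_2,
\]
leaving the covering unchanged elsewhere. This gives a versal family
$\Sigma_\beta\to\PP^1$ whose total space, slightly enlarged, is Stein. So $f$
extends to maps $\Sigma_\beta\to X^\circ$ over $\PP^1$. A spray along the fibres
of $z$ identifies the nearby maps over $\PP^1$ with small pairs of functions on
$\Sigma_\beta$.

Near each special point the functions on $\Sigma_\beta$ form a free module over
the functions of $z$. So the global functions are the kernel of a split
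surjective \v Cech differential which depends holomorphically on $\beta$. They
form a Banach bundle, and this gives $\cM(\Sigma)$. The last statement follows
from openness of versality and the exact sequence
$0\to f^*T_{X^\circ/\PP^1}\to N\to T^1_{\Sigma/\PP^1}\to0$.
\end{proof}

We will also need families of curves that can be glued into a small hole. Fix a
chart of $X^\circ$ with first coordinate $z$. A \emph{jet} is a triple
$\iota=(z_*,b,v)\in\CC\times\CC^2\times\CC^2$. It stands for a graph through the
base point $(z_*,b)$ with derivative $v$.

\begin{definition}
\label{Def:filler}
Let $\iota_0$ be a jet based over the centre of a disc $\DD$. A \emph{filler} at
$\iota_0$ is a bounded holomorphic map $P(\iota,\gamma)\in W_+^2$, defined for
$\iota$ near $\iota_0$ and small $\gamma\in W_-^2$, together with planar curves
$C(\iota,\gamma)$ in $X$, such that:
\begin{enumerate}
\item $P(\iota,\gamma)$ has the jet $\iota$, and its graph over $\DD$ stays in a
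compact subset of the chart;
\item $P(\iota,\gamma)+\gamma$ is a boundary loop of $C(\iota,\gamma)$, and near
this loop the curve lies over the exterior of $\DD$.
\end{enumerate}
\end{definition}

%=====================================================================
\section{From interpolation to density of slopes}
\label{Sec:slopes}

\begin{theorem}
\label{Thm:slopes}
We have $\Lambda_j=\PP^1$ for every branch $j$.
\end{theorem}

\begin{proof}
By continuity, $F_i(\tau)\in\Lambda_\bi$ for all regular
$\tau\in\prod_{j\neq i}\Lambda_j$. By (A1), each $\Lambda_j$ is mapped into each
$\Lambda_k$ by a composition of links.

\textsc{Step I. An operation in two variables.}
Let $j$ be as in (A3) and put $\Lambda=\Lambda_j$. The transformation in (A3)
maps $\Lambda$ into itself. By (A2) it moves some point of $\Lambda$. In a
suitable coordinate it is $\tau\mapsto\mu\tau$ with $|\mu|<1$ and
$\mu\notin\RR$, and $1\in\Lambda$. So $\Lambda$ contains $0$ and all $\mu^n$,
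$n\ge0$. In particular every $\Lambda_k$ is infinite.

Into two of the arguments of $F_\bj$ substitute M\"obius transformations carrying
$\Lambda$ into the corresponding $\Lambda_k$. Consider the maps of degree $5$
which take the images of $0$ as values at these two branches. They form a
nine-dimensional family, and are determined by their values at the other nine
arguments. Hence a Zariski general choice of those nine values in the sets
$\Lambda_k$ comes from such a map, with finite value at $t_\bj$. The resulting
function of two variables is holomorphic at $(0,0)$. Both of its partial
derivatives are non-zero there, by \eqref{Eq:derivative} below.

Multiply this function by a high power of $\mu$. For a small closed disc $D$
about $0$ we obtain a holomorphic map
\[
G:D\times D\longrightarrow\tfrac12D
\]
which sends pairs of points of $\Lambda$ to $\Lambda$. Its partial derivatives
vanish nowhere and have modulus at most $1/2$.

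\textsc{Step II. Fine nets.}
Composing $G$ with itself gives maps $G_m:D^m\to\frac12D$ preserving $\Lambda$.
Let $c_m=G_m(0)$, and let $\kappa_1,\dots,\kappa_m\neq0$ be the partial
derivatives at $0$. We claim that there is $c>0$, independent of $m$, such that
$\Lambda$ is $2\epsilon$-dense in the disc of radius $cm\epsilon$ about $c_m$ for
all $\epsilon<\epsilon(m)$.

Since $\mu\notin\RR$, there is $n_0$ such that any $n_0$ consecutive powers of
$\mu$ include one within angle $\pi/3$ of any given direction. Let $w\in\CC$
with $|w|\ge\epsilon$. For each $k$ we can find $d=\kappa_k\mu^n$ with
$|\mu|^{n_0}\epsilon/2\le|d|\le\epsilon/2$, at angle at most $\pi/3$ from $w$.
Then $|w-d|\le|w|-|d|/4$. Use $k=1,\dots,m$ in turn, taking $d=0$ once the
remainder is smaller than $\epsilon$. We see that every $w$ with
$|w|\le|\mu|^{n_0}m\epsilon/8$ is within $\epsilon$ of a sum
$\sum\kappa_k\tau_k$ with $\tau_k\in\Lambda$ and $\tau_k=O_m(\epsilon)$. Since
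$G_m(\tau)=c_m+\sum\kappa_k\tau_k+O_m(\epsilon^2)$, the claim follows.

\textsc{Step III. Interior points.}
Let $\tau_*$ be the fixed point of $G(\cdot,c_m)$. For $\epsilon$ small, the image
under $G(\tau_*,\cdot)$ of the disc of Step~II contains the disc $D_*$ of radius
$c'm\epsilon$ about $\tau_*$. So each $\tau\in D_*$ is within $C\epsilon$ of
$G(\tau_*,\tau')$ for some $\tau'\in\Lambda$. Hence $\tau=G(\tau'',\tau')$ with
$|\tau''-\tau_*|\le C'\epsilon$. The constants $c',C,C'$ do not depend on $m$.
Fix $m$ so large that $\tau''\in D_*$, and repeat with $\tau''$. Then $\tau$ lies
in the image of $D$ under arbitrarily long compositions of the contractions
$G(\cdot,\tau')$. These images meet $\Lambda$, so $D_*\subset\Lambda$. Thus every
$\Lambda_k$ has interior points.

\textsc{Step IV. Irregular data.}
Suppose that $\tau_j$ is an interior point of $\Lambda_j$ for all $j\ne i$, and
that $\tau$ is not regular. We show that $\Lambda_\bi=\PP^1$.

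Let $Z\subset(\PP^1)^{12}$ be the set of twelve slopes which contain the values
of some non-zero section. It is the zero locus of a determinant. Sections
vanishing at exactly $k$ of the $t_j$ account for a subset of dimension at most
$11-k$. So $Z$ is a hypersurface, and the values of maps of degree $5$ are dense
in it. Irregularity of $\tau$ implies that $(\tau_i,\tau)\in Z$ for every
$\tau_i$. Approximating this point by the values of maps of degree $5$ gives
$\tau_i\in\Lambda_\bi$.

\textsc{Step V. The inradius.}
Give $\PP^1$ the metric of the unit sphere. Suppose the theorem is false. Let
$r\in(0,\pi)$ be the least of the inradii of the $\Lambda_k$, attained by
$\Lambda_\bi$. For $j\ne i$ let $\tau_j$ be the centre of a disc of radius $r$ in
$\Lambda_j$. By Step~IV, $\tau$ is regular. Let $a$ be its solution and put
$\psi_k=a(t_k)(\Res_{t_k}\Theta)^{1/2}$. Applying \eqref{Eq:residue} to
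$\det(a,\dot a)$ for a variation $\dot a$ shows that, in the spherical metric,
\begin{equation}
\label{Eq:derivative}
|\partial_jF_i(\tau)|=|\psi_j|^2/|\psi_i|^2.
\end{equation}
This formula holds for all regular $\tau$. Applying \eqref{Eq:residue} to
$a\otimes a$ gives $\sum_k\psi_k\otimes\psi_k=0$. Therefore
\[
\kappa:=\sum_{j\ne i}|\partial_jF_i(\tau)|\ge1,
\]
with equality only if each $\psi_j\otimes\psi_j$ is a real multiple of
$\psi_i\otimes\psi_i$. In that case $a$ is a scalar polynomial times a constant
vector. By uniqueness of the solution, this polynomial is some $y_J$. This
contradicts (A4), so $\kappa>1$.

Fix $\kappa'\in(1,\kappa)$ and a small $\epsilon$. Let each $\tau_j'$ range over
the disc of radius $\epsilon$ about $\tau_j$. Then $F_i(\tau')$ covers the disc
of radius $\kappa'\epsilon$ about $F_i(\tau)$. A rotation through an angle less
than $r-\epsilon$ keeps each $\tau_j'$ in $\Lambda_j$. By equivariance it keeps
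$F_i(\tau')$ in $\Lambda_\bi$. So $\Lambda_\bi$ contains a disc of radius
$r+(\kappa'-1)\epsilon$, a contradiction.
\end{proof}

\begin{corollary}
\label{Cor:links}
For each $j$, the links from $j$ to $j$ with side slopes in the sets
$\Lambda_k^\circ$ are dense in $\PGL_2$.
\end{corollary}

\begin{proof}
By Theorem~\ref{Thm:slopes} we may allow arbitrary side slopes. Let
$A(t)=\prod_{m=1}^5(t-C_m)$, where the $C_m$ are $2\times2$ matrices whose ten
eigenvalues are the $t_k$ with $k\ne j,\bj$. Take as side slopes the images of
the $A(t_k)$. If $a$ satisfies the ten conditions, then $\operatorname{adj}(A)a$
is $\det A$ times a constant vector. So the solutions are spanned by the columns
of $A$, and the link is $A(t_\bj)A(t_j)^{-1}$.

Let the $C_m$ vary in their conjugacy classes. By induction on the number of
factors, $A(t_\bj)A(t_j)^{-1}$ ranges over the product of the conjugacy classes
of the $(t_\bj-C_m)(t_j-C_m)^{-1}$. These classes are semisimple and not central.
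The trace is non-constant on the product of two such classes, so this product is
already dense in $\PGL_2$.
\end{proof}

%=====================================================================
\section{Caps and limit curves}
\label{Sec:caps}

\subsection{Caps from trees}
Let $\DD_j$ be the disc of small radius $r$ about $z(\nu(t_j))$. We regard it as
a disc in the branch $j$ of $\Gamma$. Near its boundary, $(z,x,y)$ are
coordinates on $X$. A loop over $\partial\DD_j$ is \emph{fillable} if it bounds
an unramified map from a nodal disc which lies over $\DD_j$ near its boundary.
Here a nodal disc is a connected nodal curve of arithmetic genus zero with one
boundary circle. For a slope $\tau$ put
\[
L_\tau=\{a\in W_+^2\mid a(0)\in\tau\}.
\]
A \emph{cap} of slope $\tau$ at $j$ is a germ at $0$ of a submanifold of $W^2$,
tangent to $L_\tau$ and consisting of fillable loops.

\begin{lemma}
\label{Lem:caps}
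For every small $r$, each $\tau\in\Lambda_j^\circ$ is the slope of a cap at $j$.
\end{lemma}

\begin{proof}
By \eqref{Eq:node}, the normal sections of the smooth disc $\DD_j$ are the
$a\in W_+^2$ with $s(a(0))=0$. So $\cM(\DD_j)$ gives a cap of slope $\sigma_j$.

For the inductive step, remove from $\PP^1$ the interiors of the discs $\DD_k$,
$k\ne\bj$, and attach $\DD_j$ by a node at $t_\bj$. Call this curve the
\emph{block} at $j$. Its map to $\Gamma$ is a local isomorphism, so its normal
bundle is the pull-back of $\cO(1)\otimes\CC^2$. Suppose we are given caps at the
eleven holes, with regular slopes $\tau$. By regularity, $H^0(N)$ maps onto
$\bigoplus_kW^2/L_{\tau_k}$, with complemented kernel. Restriction to
$\partial\DD_j$ identifies this kernel with $L_{F_\bj(\tau)}$. So the
deformations of the block whose eleven loops lie on the given caps form a
manifold. Its image in $W^2$ is a cap of slope $F_\bj(\tau)$.
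\end{proof}

\subsection{Infinite chains}
The size of the cap in Lemma~\ref{Lem:caps} depends on the tree. We now build
caps of uniform size. Fix linear coordinates $(x,y)$ on $\CC^2$ and write
\[
W^2=Y\oplus Y',\qquad Y=L_0,\qquad Y'=W_-^2\oplus\CC\cdot(1,0),
\]
with projections $\pi,\pi'$. Define $\ell:Y\to Y'$ by $\ell(x,y)=(y(0),0)$, so
that $L_\tau$ is the graph of $\tau\ell$. For $\rho>0$ let $\cE$ be the Banach
space of holomorphic maps $E$ from the ball of radius $\rho$ in $Y$ to $Y'$ with
finite norm
\[
\|E\|=\sup_b|E(b)|/|b|^2.
\]

Suppose we are given finitely many contractions $g_k$ of $\Delta$. For a word
$w=k_1\dots k_n$ put $g_w=g_{k_1}\circ\dots\circ g_{k_n}$ and $r_w=|g_w'(0)|$. An
infinite word $\omega$ determines the slope $\tau(\omega)=\lim g_w(0)$, the limit
being taken over its prefixes $w$.

\begin{proposition}
\label{Prop:chains}
There are $r,\rho,K_0,C>0$, and for each branch finitely many M\"obius
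contractions $g_k$ of $\Delta$, with the following properties.
\begin{enumerate}
\item $g_k(2\Delta)\subset\Delta$ and
$\frac12\Delta\subset\bigcup_kg_k(\frac14\Delta)$.
\item Each infinite word $\omega$ determines $E_\omega\in\cE$ with
$\|E_\omega\|\le K_0$. The graph $L_\omega$ of $\tau(\omega)\ell+E_\omega$ is a
uniform limit of graphs consisting of fillable loops. The loops of $L_\omega$
extend holomorphically to an inner annulus.
\item If $\omega,\omega'$ have a common prefix $w$, then
$\|E_\omega-E_{\omega'}\|\le Cr_w$.
\end{enumerate}
\end{proposition}

We call these data a \emph{chain system} for the chosen coordinates.

\begin{proof}
Fix a branch $j$ and a small number $q>0$. Let the $c_k$ form a $q/8$-net in
$\frac12\Delta$. By Corollary~\ref{Cor:links} choose links $g_k$ from $j$ to $j$,
with side slopes in the sets $\Lambda^\circ$, close to $\tau\mapsto c_k+q\tau$.
Then (1) holds, and the difference quotients of $g_k$ on $2\Delta$ have modulus
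between $q/2$ and $2q$.

\textsc{One link.}
Consider the deformations of the block at $j$ whose loops at the ten holes other
than $j$ lie on caps with the side slopes of $g_k$. They form a manifold. Such a
curve has two more loops. Let $a$ be the boundary of the attached disc, and
$\tilde a$ the boundary of the hole $j$. For $\tau\in2\Delta$ put
\[
b=\pi a,\qquad\xi=\pi'\tilde a-\tau\ell(\pi\tilde a).
\]
By regularity, and because $g_k(\tau)$ is finite, $(b,\xi)$ are coordinates on
the manifold near the origin. Write
\[
\pi\tilde a=B(\tau,b,\xi),\qquad \pi'a=g_k(\tau)\ell(b)+G(\tau,b,\xi).
\]
At the origin $\partial_bG=0$. We claim that for small $r$
\begin{equation}
\label{Eq:small}
\|\partial_bB\|\le C_0\sqrt q,\qquad\|\partial_\xi G\|\le C_0\sqrt q
\end{equation}
there, with an absolute constant $C_0$.

Let $\psi$ be the section satisfying the ten side conditions with value
$(g_k(\tau),1)$ at $t_\bj$. We use the trivialization of $\cO(1)$ at the node, in
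which $\Theta$ has opposite residues at $t_j$ and $t_\bj$. By \eqref{Eq:residue}
the linear map underlying the link has determinant one. Hence
$\psi(t_j)=\pm g_k'(\tau)^{1/2}(\tau,1)$. Take $r$ so small that $\psi$ is nearly
constant on $\DD_j$ and $\Theta$ is nearly its polar part there. Now
$\partial_bB$ sends $b=(x,y)$ to $y(0)\,\pi\psi$, which gives the first bound.
The residue theorem, applied to the determinant of $\psi$ and a tangent vector
with $b=0$, shows that $\partial_\xi G$ sends $\xi$ to the multiple of $(1,0)$
with coefficient
\[
\pm\frac1{2\pi i\Res_{t_j}\Theta}\oint_{\partial\DD_j}\det(\psi,\xi)\,\Theta.
\]
This gives the second bound.

\textsc{Iteration.}
The loop $\tilde a$ lies on the graph of $\tau\ell+E$ exactly when
$\xi=E(B(\tau,b,\xi))$. Let $\|E\|\le K_0$, and let $\rho$ be small depending on
$K_0$. Then this equation has a unique small solution $\xi(b)=O(|b|^2)$ for
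$|b|<\rho$. Put
\[
\cR_k(\tau,E)(b)=G(\tau,b,\xi(b)).
\]
If the graph of $\tau\ell+E$ consists of fillable loops, then so does the graph
of $g_k(\tau)\ell+\cR_k(\tau,E)$.

By \eqref{Eq:small}, $\cR_k$ is Lipschitz in $E$ with constant
$C_0^3q^{3/2}+O(\rho)$. We fix $q$ at the outset so that $C_0^3q^{3/2}<q/4$. The
norms $\|\cR_k(\tau,0)\|$ stay bounded as $\rho\to0$. Take $K_0$ larger than twice
this bound, and then take $\rho$ small. Then $\cR_k(\tau,\cdot)$ preserves the
ball of radius $K_0$. By Cauchy's estimate in $\tau$, for $\tau,\tau'\in\Delta$,
\begin{equation}
\label{Eq:contraction}
\|\cR_k(\tau,E)-\cR_k(\tau',E')\|\le C_1|\tau-\tau'|+\tfrac q4\|E-E'\|.
\end{equation}

Start from one cap with slope in $\Delta$, whose non-linear part we may assume to
have norm at most $K_0$. Apply the maps
$(\tau,E)\mapsto(g_k(\tau),\cR_k(\tau,E))$ along the prefixes of $\omega$. By
\eqref{Eq:contraction} the results converge, and we call the limit
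$(\tau(\omega),E_\omega)$. We have
$E_{k\omega}=\cR_k(\tau(\omega),E_\omega)$, so each loop of $L_{k\omega}$ bounds
a deformed block. This proves (2).

If $\omega,\omega'$ have a common prefix $w$ of length $n$, iterating
\eqref{Eq:contraction} gives
\[
\|E_\omega-E_{\omega'}\|\le
C_1\sum_{m=1}^n\Big(\frac q4\Big)^{m-1}\Big(\frac2q\Big)^m
|\tau(\omega)-\tau(\omega')|+2K_0\Big(\frac q4\Big)^n.
\]
Here $r_w\ge(q/2)^n$, and $|\tau(\omega)-\tau(\omega')|=O(r_w)$ by Koebe's
distortion theorem. This proves (3). The constants can be chosen in common for
the twelve branches.
\end{proof}

The manifold $L_\omega$ depends on the word $\omega$ and not only on its slope.
The following lemma replaces the implicit function theorem.

\begin{lemma}[Selection]
\label{Lem:selection}
Given finitely many chain systems, there is $\eta>0$ with the following property.
Let $e$ run through any finite set. To each $e$ assign one of the systems, a
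branch and a word $w_e$. For each tuple $\omega=(\omega_e)$ of infinite words
extending the $w_e$, let numbers $H_e(\omega)\in g_{w_e}(\frac12\Delta)$ be given.
Suppose that
\[
|H_e(\omega)-H_e(\omega')|\le\eta\max_{e'}\|E_{\omega_{e'}}-E_{\omega'_{e'}}\|.
\]
Then there is $\omega$ with $H_e(\omega)=\tau(\omega_e)$ for all $e$.
\end{lemma}

\begin{proof}
We lengthen the words one letter at a time, keeping the hypothesis. Choose $e$
with $r_{w_e}$ maximal, and choose one $\omega$. By
Proposition~\ref{Prop:chains}(1), $H_e(\omega)\in g_{w_ek}(\frac14\Delta)$ for
some $k$. By Koebe's theorem, this set has distance at least $cr_{w_e}$ from the
complement of $g_{w_ek}(\frac12\Delta)$, where $c>0$ depends only on the systems.
By Proposition~\ref{Prop:chains}(3), $H_e$ varies by at most $\eta Cr_{w_e}$. So
for $\eta<c/C$ we may replace $w_e$ by $w_ek$. In the limit all the words become
infinite, and they give the required $\omega$.
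\end{proof}

\subsection{Rigid limit curves}

\begin{definition}
A \emph{limit curve} is a connected curve of arithmetic genus zero as in
Lemma~\ref{Lem:moduli}, each of whose boundary loops $a_e$ lies on a manifold
$L_{\omega_e}$ from a chain system. Near $a_e$ the curve is required to lie over
the exterior of the corresponding disc. It is \emph{rigid} if
\[
\cD:H^0(N)\longrightarrow\bigoplus_eW^2/T_{a_e}L_{\omega_e}
\]
is an isomorphism.
\end{definition}

\begin{lemma}
\label{Lem:closing}
A rigid limit curve is a limit in $\cM(\Sigma)$ of curves which extend to
unramified stable maps of genus zero.
\end{lemma}

\begin{proof}
It is a non-degenerate solution of the holomorphic equations
$a_e\in L_{\omega_e}$. Such a solution persists when the $L_{\omega_e}$ are
replaced by uniformly close graphs. Apply Proposition~\ref{Prop:chains}(2) and
glue in the nodal discs.
\end{proof}

Fix a general point $\nu(t_0)$ of $\Gamma$. Near it $(z,x,y)$ is a chart of $X$,
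and $\Gamma$ is given by $x=y=0$.

\begin{proposition}
\label{Prop:seed}
There are finitely many chain systems, and a neighbourhood $U_0$ of $\nu(t_0)$
which is the product of a disc and a ball, with the following property. Let
$\eta$ be as in Lemma~\ref{Lem:selection}. Then every point of
\[
V=U_0\setminus\Gamma
\]
is the base point of a jet $\iota_0$ such that:
\begin{enumerate}
\item There is a filler at $\iota_0$ depending holomorphically, with uniform
domain and bounds, on $\bE=(E_1,\dots,E_{22})$ with $\|E_e\|<2K_0$. Its curves are
immersed in $X^\circ$ and have $22$ further boundary loops, lying on the graphs
of $H_e\ell+E_e$. The functions $H_e(\iota,\gamma,\bE)$ are holomorphic and take
values in $g_{w_e}(\frac12\Delta)$ for fixed words $w_e$. They are
$\eta/2$-Lipschitz in $\bE$ for $\|E_e\|\le K_0$.
\item Every jet near $\iota_0$ is a jet of a smooth rigid limit curve.
\end{enumerate}
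\end{proposition}

\begin{proof}
Fix a line in $\CC^2$. Choose coordinates in which it has slope $0$, and a chain
system for these coordinates. Join two copies of $\PP^1$, left and right, at the
two branches of one node of $\Gamma$. Remove the discs at the other $22$
branches, and call the result $\Sigma$.

\textsc{Step I. Four first-order deformations.}
Let $y(t)$ have degree $5$ and no zeros among $t_0,\dots,t_{12}$. Choose two
sections $a_L$ on the left and two sections $a_R$ on the right, all close to
$(0,y)$. We require that all four have the same value $a_0$ at the node, and that
both sections $a_L$ have slope $0$ at $t_0$. Otherwise we take them general. Then
they define maps of degree $5$, their slopes at the holes lie in $\frac14\Delta$,
and
\begin{equation}
\label{Eq:general}
s(a_0)\ne0,\qquad\det(d_L,d_R)\ne0.
\end{equation}
Here $d_L$ is the difference of the derivatives $a_L'$ at the node for the two
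choices of $a_L$, in the coordinate $u$ of \eqref{Eq:node}. The vector $d_R$ is
defined in the same way using $v$.

For each of the four sections and each of its holes, let $\tau_e$ be the slope
there. By Proposition~\ref{Prop:chains}(1), choose an infinite word $\omega_e$
such that $\tau_e\in g_w(\frac14\Delta)$ for all its prefixes $w$. Each of the
four pairs $a=(a_L,a_R)$ now defines equations $a_e\in L_{\omega_e}$ on
$\cM(\Sigma)$. The origin is a solution. The linearization there reduces to $22$
conditions on a $22$-dimensional space of sections, and its kernel is spanned by
$a$. So near the origin the equations reduce to one holomorphic equation
$\kappa(\lambda)=0$ in one variable, with $\kappa(0)=\kappa'(0)=0$.

\textsc{Step II. A second-order obstruction.}
We show that $\kappa''(0)\ne0$ for at least one of the four pairs. Otherwise each
pair extends to a solution modulo $\lambda^3$. Near the node we can write on this
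family of curves
\[
(x,y)=\lambda\big(a_L(u)+a_R(v)-a_0\big)+\lambda^2\big(b+b_L(u)+b_R(v)\big),
\]
with $b\in\CC^2$ and $b_L(0)=b_R(0)=0$. On an annulus in the left branch,
\eqref{Eq:node} gives $v=\lambda s(a_L(u))/u+O(\lambda^2)$. So there the
coefficient of $\lambda^2$ in $(x,y)$ is
\[
b+b_L(u)+a_R'\,s(a_L(u))/u.
\]
Fix $a_L$ and subtract the second-order terms for the two choices of $a_R$. The
difference is a normal section $\delta$ on the left component with a simple pole
at the node. It extends over the eleven holes with values in the $\tau_e$. So
$\det(a_L,\delta)\Theta$ has a pole only at the node, and its residue there
vanishes. Subtract these residue equations for the two choices of $a_L$. If
$\beta$ is the alternating sum of the four constants $b$, we get
\[
\det(a_0,\beta)+s(d_L)\det(a_0,d_R)+s(a_0)\det(d_L,d_R)=0.
\]
The right component gives in the same way
\[
\det(a_0,\beta)+s(d_R)\det(a_0,d_L)+s(a_0)\det(d_R,d_L)=0.
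\]
By the linear relation among three vectors in $\CC^2$,
\[
s(d_L)\det(a_0,d_R)-s(d_R)\det(a_0,d_L)=s(a_0)\det(d_L,d_R).
\]
Subtracting the two equations therefore gives $3s(a_0)\det(d_L,d_R)=0$. This
contradicts \eqref{Eq:general}.

Fix a pair $a$ with $\kappa''(0)\neq0$, and take long prefixes $w_e$ of its
words. For all words extending the $w_e$, the reduced equation is uniformly close
to $\kappa$. So it has exactly two zeros, with multiplicity, in a fixed small
disc. One of them is the origin. Hence, for such words, \emph{every solution
other than the origin in a fixed neighbourhood of the origin is rigid.}

\textsc{Step III. The filler.}
Remove one more disc $\DD$, about $t_0$ on the left component. On the
deformations of this curve impose the following conditions. At the $22$ holes,
$a_e-E_e(\pi a_e)\in W_+^2$. At $\DD$, the boundary loop is $P+\gamma$, where
$P\in W_+^2$ has the jet $\iota=(z_*,b,v)$. Finally, $18$ auxiliary linear
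functionals vanish.

The polar parts of a normal section at the $23$ holes can be prescribed freely.
The sections without polar parts form a $22$-dimensional space, which maps onto
the $1$-jets at $t_0$. So we can choose the auxiliary functionals to vanish on
$a$ and to make the linearized system invertible. As the $E_e$ vanish to second
order, there is a unique small solution for all small $(b,v,\gamma)$ and $z_*$
near the centre $z_0$ of $\DD$. It is holomorphic in all the data, including
$\bE$.

For small $\lambda\ne0$ let $\iota_\lambda$ be the jet of $\lambda a$ at $t_0$.
Restrict to $|z_*-z_0|<c$, to $(b,v)$ within $c|\lambda|$ of their values for
$\iota_\lambda$, and to $|\gamma|<c|\lambda|$. The solution is then
$\lambda(a+O(c)+O(\lambda))$, and it varies with $\bE$ by $O(\lambda^2)$. For
small $c$ and $\lambda$ the curve is immersed, and its node is smoothed since
$s(a_0)\ne0$. The equation
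\[
\pi'a_e-E_e(\pi a_e)=H_e\,\ell(\pi a_e)
\]
defines $H_e=\tau_e+O(c)+O(\lambda)$, which lies in $g_{w_e}(\frac12\Delta)$. By
Cauchy's estimate, $H_e$ is Lipschitz in $\bE$ with constant $O(\lambda)$.

\textsc{Step IV. Conclusion.}
As $\lambda$ varies, the points $b$ allowed in Step~III fill the part near $0$ of
an open cone about the chosen line. Finitely many such cones cover
$\CC^2\setminus\{0\}$. This determines the chain systems, hence $\eta$. Taking
$U_0$ small gives (1). For (2), carry out Step~III without removing $\DD$, and
apply Lemma~\ref{Lem:selection}. This gives a smooth limit curve with the
prescribed jet, and it is rigid by Step~II.
\end{proof}

%=====================================================================
\section{Filling holes}
\label{Sec:filling}

\begin{proposition}
\label{Prop:filling}
Let $\Sigma\subset\PP^1$ be the complement of finitely many open round discs with
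disjoint closures, and let $\zeta_0\in\Sigma$. Let $f$ be an immersion of a
neighbourhood of $\Sigma$ in $X^\circ$, with $z\circ f$ non-constant. Let $O$ be
an open subset of a chart with first coordinate $z$. Assume that every point of
$O$ is the base point of a jet with a filler. Let $D_1,\dots,D_m$ be some of the
removed discs, and assume that each $f|_{\partial D_k}$ is a null-homotopic loop
in $O$.
\begin{enumerate}
\item The map $f$ is a uniform limit on $\Sigma$ of maps $f_h$, with
$f_h(\zeta_0)=f(\zeta_0)$, which extend to planar curves of the following form.
The domain is obtained from $\Sigma\cup\bigcup D_k$ by replacing finitely many
small discs in the $D_k$ by curves of the fillers.
\item Suppose that $O=V$, with the fillers of Proposition~\ref{Prop:seed}, and
that the $D_k$ are all the removed discs. Then the extensions can be chosen to be
smooth limit curves.
\end{enumerate}
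\end{proposition}

\begin{proof}
Use a coordinate $\zeta$ on $\PP^1$ with $\infty$ in the interior of $\Sigma$.
Extend $f$ smoothly over the $D_k$ with values in $O$. We can arrange that it
remains a holomorphic immersion outside smaller concentric discs $D_k'$. On $D_k$
write $f=(f_1,f_2)\in\CC\times\CC^2$. We write
$\widehat\beta(\zeta)=\frac1\pi\int\beta(\xi)(\zeta-\xi)^{-1}dA(\xi)$ for the
Cauchy transform.

\textsc{The poles.}
The vectors $(1,v)$ allowed by a filler span $\CC^3$. By compactness, finitely
many fillers suffice over $\overline{D_k}$, and they provide a basis of such
vectors at each point, with uniform margins. Take a square grid of mesh $h$. For
each square $Q$ meeting some $D_k'$, write
\[
\frac1\pi\int_Q\frac{\partial f}{\partial\bar\zeta}\,dA
=\sum_j\epsilon_j(1,v_j)
\]
as a sum of six terms, two for each vector of such a basis. We can arrange
$|\epsilon_j|=Mh^2$ for a fixed large $M$. To each term assign a point
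$\zeta_j\in Q$, so that all these points have mutual distance at least $4ch$,
with $c>0$ fixed. The filler $P_j$ assigned to the term is defined in a
neighbourhood of fixed size of the jet $(f(\zeta_j),v_j)$ and of $\gamma=0$.

\textsc{The first coordinate.}
Put
\[
e_h=\sum_j\frac{\epsilon_j}{\zeta-\zeta_j}-\widehat{\bar\partial f_1}
+\mathrm{const},\qquad R=z\circ f+e_h,
\]
with the constant chosen so that $e_h(\zeta_0)=0$. Then $R$ is meromorphic on
$\Sigma\cup\bigcup D_k$, and $e_h\to0$ near $\Sigma$ as $h\to0$. Let
$T=\log(1/h)$. For $|\zeta-\zeta_j|\le2ch$ we have
$\sum_{i\neq j}h^2/|\zeta-\zeta_i|^2=O(T)$. Hence there
\begin{equation}
\label{Eq:R}
R=z_j+\frac{\epsilon_j}{\zeta-\zeta_j}+O(T|\zeta-\zeta_j|),\qquad
R'=-\frac{\epsilon_j}{(\zeta-\zeta_j)^2}+O(T).
\end{equation}
Comparing the sum with the integral gives $z_j=f_1(\zeta_j)+O(hT)$. So $R$ maps a
disc $U_j\ni\zeta_j$, of diameter $O(h^2)$, biholomorphically onto the exterior
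in $\PP^1$ of the disc of $P_j$. These are the discs to be replaced.

\textsc{The other coordinates in a hole.}
We introduce two small parameters. The first is a holomorphic function
$u\in W_+^2$ on each $D_k$. The second is a function $\beta$ in a
finite-dimensional space, to be chosen, of smooth $\CC^2$-valued functions
supported in the $D_k'$. For one index $j$ in each square $Q$, add
$(\pi\epsilon_j)^{-1}\int_Q\beta\,dA$ to $v_j$. On $D_k$ define the meromorphic
function
\[
a^0=f_2-\widehat{\bar\partial f_2}+u+
\sum_j\frac{\epsilon_jv_j}{\zeta-\zeta_j}.
\]
Here and below the sums and transforms are taken in $D_k$.

The unknowns are $(b_j,\gamma_j)\in\CC^2\oplus W_-^2$, in balls of fixed radius
about $(f_2(\zeta_j),0)$. Write
\[
P_j\big((z_j,b_j,v_j),\gamma_j\big)=b_j+v_j(z-z_j)+p_j(z).
\]
Then $p_j=O(|z-z_j|^2)$ uniformly. Let $\Phi_j$ be the principal part of the
Laurent series of $p_j\circ R$ on the annulus $h/2T\le|\zeta-\zeta_j|\le2ch$. It
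continues holomorphically up to $\partial U_j$, because $p_j\circ R$ does. Our
candidate on $D_k\setminus\bigcup U_j$ is the map $(R,a)$ with
\[
a=a^0+\sum_j\Phi_j.
\]
By \eqref{Eq:R}, $p_j\circ R=O(h^2T^2)$ on the annulus. At distance $d\ge h/T$
from $\zeta_j$ it follows that $\Phi_j=O(h^3T/d)$ and $\Phi_j'=O(h^3T/d^2)$.
Summing, we get
\begin{equation}
\label{Eq:errors}
\sum_j\Phi_j=O(h^{9/10}),\qquad\sum_j\Phi_j'=O(h^{9/10})
\end{equation}
at all points at distance at least $h/T$ from the poles. Likewise
$\sum_i\Phi_i-p_j\circ R$ is holomorphic and $O(h^{9/10})$ for
$|\zeta-\zeta_j|\le ch$.

Thus $a-v_j(R-z_j)-p_j\circ R$ extends holomorphically over $U_j$. There it has
the form $(\tilde b_j+\tilde\gamma_j)\circ R$ with $\tilde b_j\in\CC^2$ and
$\tilde\gamma_j\in W_-^2$. Uniformly in $j$,
\[
\tilde b_j=(f_2+u+\widehat\beta)(\zeta_j)+o(1),\qquad\tilde\gamma_j=o(1).
\]
The holomorphic map $(b_j,\gamma_j)_j\mapsto(\tilde b_j,\tilde\gamma_j)_j$ varies
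by $O(h^{9/10})$ in the supremum norm. By Cauchy's estimate it is a contraction
on slightly smaller balls. So for small $h$ it has a fixed point, holomorphic in
$(u,\beta)$ in a ball independent of $h$.

At the fixed point, $a=(P_j+\gamma_j)\circ R$ on $\partial U_j$. So the curve of
the filler can be glued in along $\partial U_j$. The map $(R,a)$ stays in the
chart: near a pole it is close to the graph of $P_j$, and elsewhere it is close
to $f+(0,u+\widehat\beta)$.

\textsc{Matching with $\Sigma$.}
Choose a spray $S(\zeta,\theta,\alpha)$ over $f$, with $\theta\in\CC$ and
$\alpha\in\CC^2$ small. We require that $z\circ S=z\circ f+\theta$ and that $S$ is
\'etale in $\alpha$ along the fibres of $z$. We look for
$f_h=S(\zeta,e_h(\zeta),\alpha(\zeta))$, with $\alpha$ holomorphic on $\Sigma$ and
$\alpha(\zeta_0)=0$. Its first coordinate is $R$. It remains to make its other
coordinates equal to $a$ on the circles $\partial D_k$. This is a holomorphic
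equation in $(\alpha,u,\beta)$. As $h\to0$ it converges, uniformly on a fixed
ball, to the equation
\[
S(\cdot,0,\alpha)=f+(0,u+\widehat\beta)\quad\text{on }\partial D_k,
\]
which is solved by the origin.

The derivative of this last equation in $(\alpha,u)$ is a \v Cech differential
for a vector bundle on $\Sigma\cup\bigcup D_k$. So it has complemented kernel and
finite-dimensional cokernel. By Runge's theorem, the functions
$u+\widehat\beta$, with $\beta$ arbitrary, are dense in $W^2$ on each circle.
Choose the space of $\beta$ so that the full derivative is surjective, and
restrict to a complement of its kernel. For small $h$ the equation then has a
unique small solution, which tends to $0$ with $h$. This proves (1).

\textsc{Selecting the chains.}
In case (2) each $P_j$ has a parameter $\bE_j$, and the solution is holomorphic in
all of them. By \eqref{Eq:errors}, it differs by $O(h^{9/10})$ from the solution
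obtained by omitting the $\Phi_j$, which does not involve the fillers. So
$(b_j,v_j,\gamma_j)$ is Lipschitz in $(\bE_i)_i$, on the balls of radius $K_0$,
with constant $o(1)$. By Proposition~\ref{Prop:seed}(1), the functions $H_e$ of
all the fillers satisfy the hypothesis of Lemma~\ref{Lem:selection}. Hence we can
choose the parameters so that every boundary loop lies on some $L_\omega$.

\textsc{Making the curve immersed.}
Before the last step we add to each $v_j$ a vector $\delta_j$ with
$|\delta_j|<h^{1/10}$. This affects none of the conclusions above. The curves of
the fillers are immersed. Next consider the points at distance at least
$h^{19/20}$ from all poles. They lie outside the $D_k'$. There the derivatives of
our sums differ from those of the integrals by $O(h^{1/20})+O(h^{1/10}T)$. So the
curve is $C^1$-close to $f$, and hence immersed.

It remains to treat the critical points $\zeta$ of $R$ within $h^{19/20}$ of some
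pole $\zeta_j$. By the argument principle there are $O(h^{-2})$ of them. By
\eqref{Eq:R} they have distance at least $h/T$ from all poles. Let $\tilde a$ be
the solution obtained by omitting the $\Phi_j$. By \eqref{Eq:errors},
$a'(\zeta)=\tilde a'(\zeta)+O(h^{9/10})$ for every choice of the $\bE_i$. As a
function of $\delta_j$ alone, $\tilde a'(\zeta)$ equals
$-\epsilon_j\delta_j/(\zeta-\zeta_j)^2$ plus a term which varies by $O(h^2T)$.
The coefficient of $\delta_j$ has modulus at least $Mh^{1/10}$. So $a'(\zeta)$ can
vanish only if $\delta_j$ lies in a certain ball of radius $O(h^{8/10})$ in
$\CC^2$. This excludes a proportion $O(h^{28/10})$ of all choices $(\delta_i)_i$.
Summing over the critical points, some choice is not excluded. For this choice
the curve is immersed, whatever chains are selected.
\end{proof}

%=====================================================================
\section{Proof of the Approximation Theorem}
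\label{Sec:proof}

\subsection{Moving the boundary}
Call a planar curve a \emph{$V$-curve} if it maps the boundary of its domain into
$V$. Let $U\subset X$ be the set of points lying on $V$-curves. It is open,
because planar curves have dominating sprays.

\begin{lemma}
\label{Lem:free-fillers}
Take any general pencil $z$, and a chart of the corresponding $X^\circ$ with
first coordinate $z$. Every point of $U$ in this chart is the base point of a jet
with a filler whose curves have all their other boundary circles in $V$.
\end{lemma}

\begin{proof}
Take a $V$-curve through the point, in general position. It lies in $X^\circ$ and
is a graph over a small disc $\DD$ near the point. Remove this disc. A spray
along the fibres of $z$ parametrizes deformations of the remaining curve by pairs
of functions. Send a deformation to the component in $W_-^2$ of its loop over
$\partial\DD$, together with the $1$-jet at $z_*$ of the component in $W_+^2$.
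The derivative of this map is split surjective, by the Cousin and Mittag-Leffler
theorems on the original bordered surface. A local holomorphic section is the
required filler.
\end{proof}

\begin{proposition}
\label{Prop:Hartogs}
We have $U=X$.
\end{proposition}

\begin{proof}
First, $\Gamma\subset U$. Indeed, restrict $\nu$ to the complement of a small disc
in $\nu^{-1}(U_0)$, and move the boundary off $\Gamma$ while keeping a given point
fixed.

Suppose that the compact set $Z=X\setminus U$ is not empty. Let $w$ denote the
three homogeneous coordinates other than $x,y$. On $X\setminus\Gamma$ consider
\[
\varphi=\log\frac{|w|^2+|x|^2+|y|^2}{|x|^2+|y|^2}.
\]
Its Levi form is positive on the kernel of the differential of $(x:y)$. So it has
at least two positive eigenvalues at every point. Let $o$ be a maximum point of
$\varphi|_Z$.

We may assume that $d\varphi(o)\ne0$, after a $C^2$-small change of $\varphi$ near
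$o$ and a move to a nearby local maximum. To see this, first subtract a small
multiple of $|\cdot-o|^2$, so that the maximum is strict and the critical point
is non-degenerate. Then add a small linear function. If the new maximum were
critical for all such functions, these maxima would fill a neighbourhood of $o$.
Then $o$ would be a local maximum of $\varphi$ on $X$, which the Levi form
excludes.

Near $o$ the set $O=\{\varphi>\varphi(o)\}$ lies in $U$. The Levi form is positive
on some vector in $\ker\partial\varphi(o)$. So there is a small embedded
holomorphic disc through $o$ on which
$\varphi-\varphi(o)$ is $c|\zeta|^2+O(|\zeta|^3)$ with $c>0$. Translating it in
the direction of the gradient shows that its boundary is null-homotopic in $O$.
Choose a pencil with $o\in X^\circ$. By Lemma~\ref{Lem:free-fillers} we can apply
Proposition~\ref{Prop:filling}(1) to this disc, with $\zeta_0$ its centre. We
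obtain a $V$-curve through $o$, a contradiction.
\end{proof}

\subsection{Removing the obstructions}

\begin{proposition}
\label{Prop:comb}
Let $f:\Sigma\to X^\circ$ be a smooth limit curve. By attaching finitely many
rigid limit curves, at points of any given non-empty open subset of $f^{-1}(V)$,
one can make it a rigid limit curve.
\end{proposition}

\begin{proof}
\textsc{The index.}
Each $T_{a_e}L_{\omega_e}$ is the graph of a bounded operator $Y\to Y'$. The map
sending a normal section to the component in $Y$ of its boundary value is
compact. So $\cD$ is a compact perturbation of the operator defined by the
boundary conditions $Y$. The index of that operator is $\chi(\overline N)$. Here
$\overline N$ is the extension of $N$ to the closed-up sphere given on each disc
by the frame $(z\partial_x,\partial_y)$, with $z$ centred on the disc.

The form $\Omega$ identifies $\det N$ with the canonical bundle of $\Sigma$. On
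each boundary loop, $\Omega(\partial_x,\partial_y,\partial_z)$ has winding number
$-1$, since $\Theta$ has simple poles. So $\deg\overline N=-2$, and $\cD$ has
index zero. Let $n$ be the common dimension of its kernel and cokernel.

\textsc{Choosing the teeth.}
By Proposition~\ref{Prop:seed}(2), there is a connected open set of pairs
$(\zeta,v)$, with $\zeta$ in the given open subset, such that $(f(\zeta),v)$ is a
jet of a smooth rigid limit curve. We may assume that $z\circ f$ is \'etale at
these points $\zeta$. Such a pair defines the functional
\[
\psi\longmapsto\Omega\big(\psi(\zeta),f'(\zeta),(1,v)\big)
\]
on $\ker\cD$. It also defines a class in $\operatorname{coker}\cD$: apply $\cD$ to
a normal section with a simple pole at $\zeta$ and residue $(1,v)$.

The functionals span the dual of $\ker\cD$, by the identity theorem. The classes
span $\operatorname{coker}\cD$. Indeed, a functional killing them also kills the
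sections with a pole of any order at $\zeta$, by differentiation in $\zeta$. Such
sections have dense boundary values by Runge's theorem. Both the functionals and
the classes depend holomorphically on $(\zeta,v)$. So for $n$ general pairs, both
form bases. Attach the corresponding $n$ rigid limit curves to $\Sigma$ by nodes.

\textsc{Rigidity.}
A normal section of the nodal curve consists of normal sections on the
components. At each node they may have simple poles in the direction of the other
branch. They satisfy two matching conditions there: the two residues give the
same smoothing of the node, and the components transverse to both branches agree.
So the index is still zero.

Take an element of the kernel. Since the $n$ classes are independent, its
residues on $\Sigma$ vanish. It therefore has no poles on the teeth, and so it
vanishes on them by their rigidity. Its restriction to $\Sigma$ is then an element
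of $\ker\cD$ killed by the $n$ functionals. Hence it is zero.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
By Proposition~\ref{Prop:generic} we may assume that $X$ has an admissible plane
section. Let $f$ be holomorphic near $K$. We may assume that $K\ne\PP^1$ and that
$K$ is smoothly bounded. Since $X$ is simply connected, $f|_K$ extends to a
continuous map $\PP^1\to X$. Cover $X$ by coordinate balls, each with a general
pencil as first coordinate. Add a fine graph to $K$, so that each complementary
region is a disc whose closure is mapped into one of these balls.

The resulting compact set has finitely many complementary components, so
Mergelyan's theorem holds for functions on it. By \cite[Thm.~1.4]{Fo2}, it then
holds for maps to any complex manifold: a continuous map which is holomorphic in
the interior is a uniform limit of maps holomorphic on neighbourhoods. So we may
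assume that $f$ is a planar curve, with $K$ in the interior of its domain, and
with each boundary circle mapped into one of the balls.

By Proposition~\ref{Prop:Hartogs} and Lemma~\ref{Lem:free-fillers}, we can apply
Proposition~\ref{Prop:filling}(1) to these circles one at a time. Before each
step we put the curve in general position for the relevant pencil. This replaces
$f$ by a $V$-curve. The set $V$ is the product of a disc and a punctured ball in
$\CC^2$, so it is simply connected. Hence Proposition~\ref{Prop:filling}(2)
replaces the $V$-curve by a smooth limit curve. By Proposition~\ref{Prop:comb} we
make it rigid, attaching teeth away from $K$. Lemma~\ref{Lem:closing} then gives
a nearby stable map of genus zero.

Each step changes the map arbitrarily little on a connected neighbourhood of $K$.
In the last step the domain is also deformed, but a small deformation of an open
Riemann surface is trivial on relatively compact subsets. So there is a component
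$F:\PP^1\to X$ of the stable map, and a holomorphic map $\phi$ from a
neighbourhood of $K$ to $\PP^1$, such that $F\circ\phi$ is as close to $f$ on $K$
as we wish. By the classical Runge theorem we may replace $\phi$ by a rational
function.
\end{proof}

\begin{remark}
\label{Rem:rigid}
The caps used above are transverse fibre products of the manifolds of
Lemma~\ref{Lem:moduli}. So their tangent spaces are the spaces of normal sections
of the filling discs. The intersection in Lemma~\ref{Lem:closing} is transverse as
well. Hence the final stable map is unramified and has $H^0(N)=0$. It is a reduced
isolated point of the moduli space of genus zero stable maps to $X$.
\end{remark}

%=====================================================================
\end{document}
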